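\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\bl}{{\bm\lambda}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}

\title{Encounters and energy exchange of billiard particles of small radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the rescaled first encounter time of two small particles in a Sinai billiard is asymptotically exponential for every ratio of their speeds. The error is a power of the diameter, uniformly in the ratio. We also show that the energies of any fixed number of elastically colliding particles converge to a Markov jump process in the rare interaction limit, for every choice of positive initial speeds.
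\end{abstract}

\section{Results}

A point particle in a dispersing billiard quickly forgets its position and direction, but it keeps its energy. If several particles of small diameter $\eps$ share the table, they collide at intervals of order $1/\eps$, and the billiard has ample time to randomize them in between. One expects their energies to follow a Markov process as $\eps\to0$. Rare interaction limits of this kind have been proposed as a way to derive heat conduction from mechanics \cite{GG08,BGNST17}. For two particles on a common Sinai table, Dolgopyat and N\'andori \cite{DN16} proved that the first encounter time is asymptotically exponential for almost every ratio of the speeds. Here we remove the exceptional set of ratios. We then go past the first collision and derive the Markov process.

The table $\cD$ is obtained from $\mathbb T^2=\R^2/\mathbb Z^2$ by removing finitely many convex scatterers with disjoint closures and $C^3$ boundaries of positive curvature. We assume finite horizon, so the lengths of free flights lie in an interval $[\tau_{\min},\tau_{\max}]\subset(0,\infty)$. The unit speed billiard flow $\Phi^t$ acts on $\Omega=\cD\times\mathcal S^1$ and preserves the normalized Lebesgue measure $\mu$. We write $e(\varphi)=(\cos\varphi,\sin\varphi)$ and denote the projection $\Omega\to\cD$ by $\Pi_q$.

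For two noninteracting particles with speeds $1$ and $\lambda\in[0,1]$, put
\[
\mathcal A_{\lambda,t,\eps}=\{(x_1,x_2)\in\Omega^2:\ |\Pi_q\Phi^sx_1-\Pi_q\Phi^{\lambda s}x_2|\le\eps\ \text{ for some } s\in[0,t]\}
\]
and
\begin{equation}\label{eq:rho}
\rho(\lambda)=\frac1{\pi|\cD|}\int_0^{2\pi}\sqrt{1-2\lambda\cos\varphi+\lambda^2}\,d\varphi\ \ge\ \frac2{|\cD|}.
\end{equation}

\begin{theorem}\label{thm1}
There are an absolute constant $a>0$ and a constant $C=C(\cD)$ such that for all $\lambda\in[0,1]$, $T\ge0$ and $\eps\in(0,1)$,
\[
\left|(\mu\times\mu)(\mathcal A_{\lambda,T/\eps,\eps})-\bigl(1-e^{-\rho(\lambda)T}\bigr)\right|\le C\eps^a .
\]
\end{theorem}

\begin{remark}
The rate printed in the March 2016 version of \cite{DN16}, where the exponential law is attributed as a conjecture to T.~Gilbert, is one half of \eqref{eq:rho}. The impact parameters that lead to an encounter fill an interval of length $2\eps$, which is counted there as $\eps$. For $\lambda=0$, formula \eqref{eq:rho} gives the familiar flux $2\eps/|\cD|$ into a fixed disk of radius $\eps$.
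\end{remark}

Now let $N\ge2$ particles of equal mass interact as hard disks of diameter $\eps$. Their centers $q_i$ move in $\cD$ and reflect from $\partial\cD$. When $q_j-q_i=\eps\omega$ with $|\omega|=1$, the velocities become
\begin{equation}\label{eq:coll}
v_i'=v_i-\langle v_i-v_j,\omega\rangle\omega,\qquad v_j'=v_j+\langle v_i-v_j,\omega\rangle\omega .
\end{equation}
Let $\Lambda^\eps(t)$ be the vector of the $N$ speeds at time $t/\eps$. We freeze it if the trajectory becomes singular; the probability that this happens in a bounded range of $t$ will be shown to tend to zero. For $\bl=(\lambda_1,\dots,\lambda_N)$ define a jump kernel $K$ by
\begin{equation}\label{eq:K}
\int g(\bl')K(\bl,d\bl')=\frac1{|\cD|}\sum_{i<j}\iiint g(\bl^{ij})\,\langle v_i-v_j,\omega\rangle_+\,d\omega\,\frac{d\varphi_i\,d\varphi_j}{(2\pi)^2}.
\end{equation}
Here $v_i=\lambda_ie(\varphi_i)$, $d\omega$ is arc length on the unit circle, and $\bl^{ij}$ is $\bl$ with $\lambda_i,\lambda_j$ replaced by $|v_i'|,|v_j'|$.

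\begin{theorem}\label{thm2}
Let $\bl\in(0,\infty)^N$ and let $f$ be a probability density on $(\Omega^N,\mu^N)$. Start the disks with speeds $\bl$, and with positions and directions distributed according to $f\,d\mu^N$ conditioned on the absence of overlaps. As $\eps\to0$, the process $\Lambda^\eps$ converges weakly in the Skorokhod space $D([0,\infty),\R^N)$ to the Markov process that starts at $\bl$ and jumps with rates $K$.
\end{theorem}

Integrating over $\bl$, we obtain the same convergence for every absolutely continuous initial distribution, and for the Liouville measure on an energy surface.

\begin{remark}
Hitting times of a fixed small target in a Sinai billiard are well understood. They are Poisson for typical targets and cluster at periodic ones \cite{FHN14,CNZ17}. Theorem \ref{thm1} shows that no resonance between the speeds, not even $\lambda=1$, produces such clustering.

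The closest result to Theorem \ref{thm2} known to us is due to Peng, Deng and Zou \cite{PDZ26}. They derive the Markov process proposed in \cite{BGNST17} for a different model, a chain of balls and pistons with Maxwellian initial velocities. Their key estimate compares trajectories before and after a small phase translation, fixing the endpoint positions in order to control the change of volume. Lemma \ref{lem:shadow} below is an estimate of the same kind. Comparing random and deterministic orbits by shadowing is a classical idea, see \cite{K88}.
\end{remark}

We have not optimized the exponent $a$. In Theorem \ref{thm2} we claim no rate of convergence, and particles initially at rest are not covered.

\section{Preliminaries}\label{sec:pre}

The only result we need from the statistical theory of billiards is the following one. It is Corollary 1.3 of \cite{BDL18}. We apply it only to functions that vanish near $\partial\cD$, and the earlier stretched exponential bound of \cite{Ch07} would also suffice.

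\begin{theorem}[Baladi, Demers, Liverani]\label{thm:mix}
There are $C,c>0$ such that for all Lipschitz functions $F_1,F_2$ on $\Omega$ and all $t\ge0$,
\[
\left|\int (F_1\circ\Phi^t)F_2\,d\mu-\int F_1\,d\mu\int F_2\,d\mu\right|\le C\|F_1\|_{\rm Lip}\|F_2\|_{\rm Lip}\,e^{-ct}.
\]
\end{theorem}

Let $N\ge1$. A \emph{state} is a point $X=(q,v)\in\cD^N\times\R^{2N}$. Besides the \emph{hard flow} defined above, we use the \emph{free flow}, in which the particles reflect from $\partial\cD$ but pass through each other. The two coincide for $N=1$. Let $\mu_\bl$ be the law of a state with speeds $\bl$ whose positions and directions have distribution $\mu^N$. It is invariant under the free flow. All speeds will stay below a fixed bound. Constants $C$ may depend on this bound, on $\cD$ and on $N$. The parameters $\eps$ and $\eta$ are always sufficiently small, and if $N\ge2$ we assume $\eta\le\eps^3$.

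The hard flow is a billiard in $\cD^N$ with \emph{walls} $\{c_\alpha=0\}$, where
\[
c_i=\dist(q_i,\partial\cD),\qquad c_{ij}=|q_i-q_j|-\eps .
\]
Two different walls are \emph{adjacent} if they involve a common particle. A trajectory of either flow is \emph{$\eta$-regular} on a time interval if
\begin{enumerate}[(R1)]
\item $|\dot c_\alpha|>\eta$ whenever $|c_\alpha|\le\eta$;
\item two adjacent walls never satisfy $|c_\alpha|\le\eta$ at the same time;
\item $|c_\alpha|>\eta$ for all $\alpha$ at both ends of the interval.
\end{enumerate}

\begin{lemma}\label{lem:reg}
For every $\bl$, the $\mu_\bl$-probability that the free trajectory is not $\eta$-regular on $[0,s]$ is at most $C(s+1)\eta^{1/3}$.
\end{lemma}

\begin{proof}
Suppose that, at some time in $[0,s+1]$, two adjacent walls have $|c_\alpha|\le C\eta$. Then both functions stay $O(\eta)$ for a time $\eta$. The corresponding set of states has measure $O(\eta^2)$. By invariance and Fubini's theorem, this event has probability $O((s+1)\eta)$. Outside it, (R2) holds.

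Suppose next that (R1) fails for $\alpha$ at time $t$. Near the wall, and as long as no adjacent wall is hit, $|\dot c_\alpha|$ is Lipschitz in time. The constant is $C$ for $\alpha=i$ and $C/\eps\le C\eta^{-1/3}$ for $\alpha=ij$. So outside the previous event $|c_\alpha|\le C\eta$ on $[t,t+\eta^{2/3}]$. Since $\{|c_\alpha|\le C\eta\}$ has measure $O(\eta)$, the same argument gives probability $O((s+1)\eta^{1/3})$. Finally, (R3) fails with probability $O(\eta)$.
\end{proof}

We recall the linearization of the hard flow (see \cite{SC87}). A flight of duration $\tau$ and a reflection act on variations of the state at a fixed time by
\begin{equation}\label{eq:lin}
(\delta q,\delta v)\mapsto(\delta q+\tau\delta v,\ \delta v),\qquad
(\delta q,\delta v)\mapsto(R\,\delta q,\ R(\delta v+\Theta\,\delta q)),
\end{equation}
respectively. Here $\bn$ is the unit normal of the wall, $H$ is its second fundamental form, $v$ is the incoming velocity, and
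\[
R=I-2\bn\bn^T,\qquad P=I-\frac{v\bn^T}{\langle v,\bn\rangle},\qquad \Theta=2|\langle v,\bn\rangle|\,P^THP .
\]
All walls are convex, so $\Theta\ge0$. If $\delta v=B\,\delta q+d$ with a symmetric $B\ge0$, then after the flight or reflection $\delta v^+=B^+\delta q^++d^+$, where, respectively,
\begin{align}
B^+&=B(I+\tau B)^{-1},& d^+&=(I+\tau B)^{-1}d,& \delta q^+&=(I+\tau B)\delta q+\tau d,\label{eq:flight}\\
B^+&=R(B+\Theta)R,& d^+&=Rd,& \delta q^+&=R\,\delta q.\label{eq:refl}
\end{align}
In both cases $B^+$ is symmetric and nonnegative, and the derivative of $B\mapsto B^+$ has norm at most one.

A \emph{kicked trajectory} follows the hard flow, except that at some prescribed integer times vectors $k_1,k_2,\ldots\in\R^{4N}$ are added to the state. We put $|k|=\max|k_n|$. Such a trajectory is $\eta$-regular if it is so on each of the intervals into which the kick times divide its time span.

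A \emph{front} at $q^0$ is a $C^2$ map $V$ from the $\eta^2$-ball about $q^0$ to $\R^{2N}$ such that $DV$ is symmetric and nonnegative and $\|DV\|,\|D^2V\|\le\eta^{-3}$. Fix a front, the initial and final times, and the kick times. The trajectory with \emph{data} $(q,k)$ starts from $(q,V(q))$ and receives the kicks $k$. Let $(q(t),v(t))$ be its state and $G(q,k)$ its final position, and set
\[
J=|\det\partial_qG|,\qquad B(t)=\partial_qv(t)\,(\partial_qq(t))^{-1}.
\]
The next lemma says that small kicks can be compensated by a change of the initial position which nearly preserves volume.

\begin{lemma}\label{lem:shadow}
There is an absolute constant $A\ge30$ with the following property. Let the trajectory with data $(q^0,k^0)$ be $\eta$-regular and of duration at most $\eta^{-1}$. Let $\delta\le\eta^{3A}$, $|k^1-k^0|\le\delta$ and $y\in\R^{2N}$, $|y|\le\delta$. Put $k^\theta=k^0+\theta(k^1-k^0)$.
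\begin{enumerate}[(a)]
\item $B(t)$ is well defined and symmetric, and $0\le B(t)\le\eta^{-5}$.
\item There is a path $q^\theta$, $0\le\theta\le1$, depending continuously on $y$, such that
\[
G(q^\theta,k^\theta)=G(q^0,k^0)+\theta y .
\]
The trajectories with data $(q^\theta,k^\theta)$ are $\eta/2$-regular, and on all of them each particle hits the same walls in the same order. The positions, the collision times, the velocities between collisions, the final value of $B$, and $\log J$ vary with $\theta$ by at most $\eta^{-A}\delta$.
\item Let $V$ be constant, let $y=0$, and fix $k^0,k^1$. Then $q^0\mapsto q^1$ is injective on the set of all $q^0$ with an $\eta$-regular trajectory, and its Jacobian differs from $1$ by at most $2\eta^{-A}\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1: Short steps.}
Consider a maximal time interval on which $c_\alpha\le\eta$. By (R2) the particles involved in $\alpha$ hit no other wall during it. By (R1), $c_\alpha$ decreases to zero and then increases, both at a rate greater than $\eta$. The interval lasts at least $\eta/C$. Hence there are $O(1)$ collisions in any time interval of length $\eta$.

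We can therefore choose $O(\eta^{-3})$ times $t_0<t_1<\cdots$ which include the two ends and the kick times, satisfy $t_{l+1}-t_l\le\eta^2$, and are at least $\eta^3$ away from all collision times. At these times all $c_\alpha\ge\eta^4$. The walls hit during a step $[t_l,t_{l+1}]$ are pairwise nonadjacent, and each is hit once, with normal velocity at least $\eta/2$. For the other walls $c_\alpha\ge\eta^4$ throughout the step.

Near the given trajectory, the flow over a step is thus a product of maps acting on disjoint groups of particles. Each factor is a flight with at most one transversal reflection, from a wall whose derivatives up to order three are $O(\eta^{-1})$. The implicit function theorem gives an absolute constant $A_0\ge10$ such that the following holds on the ball of radius $\eta^{2A_0}$ about the state at the beginning of the step. The step map is $C^2$. This map, its derivative $M_l$, the collision times and the intermediate positions have Lipschitz constants at most $\eta^{-A_0}$. The same walls are hit, and the regularity conditions persist with $\eta/2$.

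Call a trajectory \emph{close} if it begins every step in the corresponding ball.

\smallskip
{\bf Step 2: The path.}
A close trajectory has $O(\eta^{-3})$ reflections, each with $\|\Theta\|\le C\eta^{-4/3}$. Kicks are translations and do not affect $B$. So \eqref{eq:flight} and \eqref{eq:refl} with $d=0$ prove (a) for all close trajectories, and show that $\partial_qG$ is invertible. Define $q^\theta$ by the differential equation
\begin{equation}\label{eq:ode}
\frac{dq^\theta}{d\theta}=(\partial_qG)^{-1}\bigl(y-\partial_kG\,(k^1-k^0)\bigr).
\end{equation}
As long as the trajectory is close, put $\xi=\partial_\theta q(t)$ and $d=\partial_\theta v(t)-B(t)\xi$. Initially $d=0$. Flights and reflections do not increase $|d|$, and each of the $O(\eta^{-1})$ kicks changes $d$ by $O(\eta^{-5}\delta)$. Hence $|d|\le C\eta^{-6}\delta$ at all times.

At the final time $\xi=y$. Going backwards, a flight increases $|\xi|$ by at most $\tau|d|$, a reflection preserves it, and a kick increases it by at most $\delta$. Thus
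\[
|\partial_\theta q(t)|\le C\eta^{-7}\delta,\qquad |\partial_\theta v(t)|\le C\eta^{-12}\delta .
\]
With $A=2A_0+30$ these bounds are much smaller than the radius of the balls. So the trajectory stays close and the solution of \eqref{eq:ode} extends to $\theta=1$. This proves (b), except for the claims about $B$ and $J$.

\smallskip
{\bf Step 3: The Jacobian.}
Write $M_l$ in blocks $M^{ij}_l$ and let $B_l=B(t_l)$. Then
\[
S_l=M_l^{11}+M_l^{12}B_l,\qquad B_{l+1}=(M_l^{21}+M_l^{22}B_l)S_l^{-1},\qquad J=\prod_l|\det S_l| .
\]
By \eqref{eq:flight} and \eqref{eq:refl}, $\|S_l^{-1}\|\le1$, and the derivative of $B_{l+1}$ with respect to $B_l$ has norm at most one. By (a), its derivative with respect to $M_l$ is $O(\eta^{-10})$. By Step 2, $\|\partial_\theta M_l\|\le C\eta^{-A_0-12}\delta$ and $\|\partial_\theta B_0\|\le C\eta^{-10}\delta$. Consequently
\[
\|\partial_\theta B_{l+1}\|\le\|\partial_\theta B_l\|+C\eta^{-A_0-22}\delta,\qquad\text{so}\qquad \|\partial_\theta B_l\|\le C\eta^{-A_0-25}\delta .
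\]
It follows that
\[
|\partial_\theta\log J|=\Bigl|\sum_l\operatorname{tr}(S_l^{-1}\partial_\theta S_l)\Bigr|\le C\eta^{-2A_0-28}\delta ,
\]
which completes (b).

In (c), the right side of \eqref{eq:ode} is a single $C^1$ vector field, defined on the open set of those $(q,\theta)$ whose trajectory is nonsingular. Its time one map is injective and $C^1$. Differentiating $G(q^1,k^1)=G(q^0,k^0)$ shows that its Jacobian is $J(q^0,k^0)/J(q^1,k^1)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{Idea of the proof}

As in \cite{DN16}, we cut time into big blocks separated by small ones. We have to compute the probability of an encounter in one big block, and to show that different big blocks are almost independent.

The first task requires a flux formula (microscopic time) and a bound on repeated encounters within a block (mesoscopic time). In \cite{DN16} repeated encounters are destroyed by varying $\lambda$, which is the source of the exceptional set. We keep $\lambda$ fixed and vary the direction of the faster particle. Its possible positions form a convex wave front that advances at least as fast as the other particle moves. The other particle can therefore touch only a very short arc of each smooth piece of this front.

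For the second task (macroscopic time) we add a tiny random kick at both ends of each small block. The first kick makes the distribution smooth, mixing spreads it over the table, and the second kick turns this weak equidistribution into closeness in total variation. The kicked system thus starts each big block afresh. By Lemma \ref{lem:shadow}, the kicks do not change the statistics.

For the rest of the paper we fix
\begin{gather*}
\eta=\eps^9,\qquad w=\eta^{3A+1},\qquad r=\eps^{1/2},\qquad \zeta=\eps^{1/(16A)},\\
L=\lceil\zeta^{-1/9}\rceil,\qquad b=L^2,\qquad h=b+L .
\end{gather*}
The big blocks are $[nh,nh+b]$ and the small blocks are $[nh+b,(n+1)h]$, for $n\ge0$. The kicks will have size $O(w)$. Note that $h\zeta^{1/3}\le C/L$ and $\eps h\le1/L$. The lemmas of this section are stated for $N$ particles, since we use them again in Section \ref{sec:hard}.

\subsection{Microscopic and mesoscopic time}

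A \emph{contact} is a moment at which two freely moving particles are at distance $\eps$ and approaching. Start the free flow from $\mu_\bl$. By invariance, the expected number of contacts of the pair $(1,2)$ with time in $dt$ and state in $dX$ is the flux $dt\,\nu_{12}(dX)$, where $q_1=q_2-\eps\omega$ and
\begin{equation}\label{eq:flux}
d\nu_{12}=\frac{\eps}{|\cD|}\,\langle v_1-v_2,\omega\rangle_+\,1_{\{q_1\in\cD\}}\,d\omega\,\frac{d\varphi_1}{2\pi}\prod_{i\ge2}d\mu(q_i,\varphi_i).
\end{equation}
Define $\nu_{ij}$ in the same way and put $\nu=\sum_{i<j}\nu_{ij}$. Omitting the indicator changes \eqref{eq:flux} by a measure of mass $O(\eps^2)$.

The same flux computation applies when the second particle is replaced by a given continuous, piecewise linear path $z$ of bounded speed. For a first particle with distribution $\mu$ it gives
\begin{equation}\label{eq:up1}
\Prob(|q_1(t)-z(t)|\le2\eps\text{ for some }t\in[0,s])\le C\eps(s+1).
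\end{equation}
If the particle has speed $1$ and $z$ has speed $\lambda$, then more precisely
\begin{equation}\label{eq:up2}
\Prob(|q_1(t)-z(t)|\le\eps\text{ for some }t\in[0,s])\le\eps\rho(\lambda)s+C\eps^2 .
\end{equation}

The following lemma is the geometric estimate behind our bounds on repeated encounters. For Theorem \ref{thm1} only a constant curve $p$ is needed.

\begin{lemma}\label{lem:fan}
Let $1\le s\le\zeta^{-1/2}$ and let $z:\R\to\mathbb T^2$ be $1$-Lipschitz. Let $I$ be an interval of length at most $2\pi$, and let $p:I\to\mathbb T^2$ be a $C^2$ curve with $|p'|,|p''|\le r$. Write $q_\varphi(t)=\Pi_q\Phi^t(p(\varphi),\varphi)$. Let $E$ be the set of $\varphi\in I$ such that
\begin{enumerate}[(i)]
\item $p(\varphi)\in\cD$ and $\dist(p(\varphi),\partial\cD)\ge3\zeta$;
\item $q_\varphi$ satisfies {\rm(R1)} on $[0,s+1]$ with $\zeta$ in place of $\eta$;
\item $|q_\varphi(t)-z(t)|\le r$ for some $t\in[\zeta,s]$.
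\end{enumerate}
Then $\mathrm{Leb}(E)\le Cs\zeta$.
\end{lemma}

\begin{proof}
{\bf Step 1: The front.}
We discard the angles within $4\zeta$ of the ends of $I$. Choose $\sigma(\varphi)$ with $\sigma'=-\langle p',e\rangle$ and $|\sigma|\le2\pi r$, and put $Q(\varphi,t)=q_\varphi(t+\sigma(\varphi))$. From now on time refers to $Q$. Each $\varphi\in E$ has an \emph{encounter time} $t\in[0.9\zeta,s+1/4]$ with $|Q(\varphi,t)-z(t)|\le8r$.

Before the first reflection,
\[
Q=p+(t+\sigma)e,\qquad \partial_tQ=e,\qquad \partial_\varphi Q=(t+O(r))e^\perp .
\]
So $(\varphi,t)$ are coordinates near $Q(\varphi,\zeta/2)$. There the vector field $V=e(\varphi)$ satisfies $DV=(t+O(r))^{-1}e^\perp\otimes e^\perp$, and it is a front in the sense of Section \ref{sec:pre}, with $N=1$ and parameter $\zeta$. By \eqref{eq:lin}, $\langle\delta q,v\rangle$ is conserved along a family of unit speed trajectories. Hence the curves $\varphi\mapsto Q(\varphi,t)$ remain orthogonal to the velocity, their length is expanded by the factor $J$, and their curvature is $\kappa=\|B\|$.

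\smallskip
{\bf Step 2: Localization.}
A straight segment spends time $O(\sqrt\zeta)$ within $2\zeta$ of a scatterer. The first flight starts at least $3\zeta$ away from $\partial\cD$, and the others have length at least $\tau_{\min}$. Thus for every encounter time $t$ there is a time $n\in(\zeta/10)\mathbb Z$ in the same flight such that
\[
n>\zeta/2,\qquad |t-n|\le C\sqrt\zeta,\qquad \dist(Q(\varphi,n),\partial\cD)>\zeta .
\]
Let $E_n$ be the set of $\varphi\in E$ for which a given $n$ has these properties. Only $O(s/\zeta)$ of these sets are nonempty, so it suffices to prove $\mathrm{Leb}(E_n)\le C\zeta^2$.

If $\varphi_0\in E_n$, its trajectory is $\zeta$-regular on $[\zeta/2,n]$. Apply Lemma \ref{lem:shadow} with no kicks and with $\delta=\zeta^{3A}$. It shows that the curve $Q(\cdot,n)$ contains a smooth arc $\Gamma$ of length $2\delta$ centered at $Q(\varphi_0,n)$. On this arc $\kappa\le2\zeta^{-5}$, the oscillation of $\kappa$ is at most $2\zeta^{2A}$, and the derivative of $\varphi$ with respect to arc length $u$ is constant up to a bounded factor. We orient $\Gamma$ so that $\Gamma'=v^\perp$ and $v'=\kappa v^\perp$, where $v(u)$ is the velocity.

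\smallskip
{\bf Step 3: Two encounters on one arc.}
Let $u_1,u_2$ correspond to points of $E_n$, with encounter times $t_1\le t_2$. Continue all rays of $\Gamma$ as straight lines to time $t_1$:
\[
Y(u)=\Gamma(u)+(t_1-n)v(u),\qquad Y'(u)=\bigl(1+(t_1-n)\kappa(u)\bigr)v^\perp(u).
\]
At $u=u_1$ the scalar factor is at least $\zeta^5$. This is clear if $t_1\ge n$. If $t_1<n$, then by \eqref{eq:flight} the factor equals $(1+(n-t_1)\|B(t_1)\|)^{-1}$, and Lemma \ref{lem:shadow}(a) applies. Hence the factor is at least $\zeta^5/2$ for all $u$. The vector $v(u)$ turns monotonically through a small angle. So $\Delta=Y(u_2)-Y(u_1)$ satisfies
\[
|\Delta|\ge\zeta^5|u_2-u_1|/4,\qquad \langle\Delta,v(u_2)\rangle\ge0 .
\]
The two encounters take place at $Y(u_1)$ and $Y(u_2)+(t_2-t_1)v(u_2)$. These points lie in a ball of radius $O(\sqrt\zeta)$, where the distance is Euclidean. Since $z$ is $1$-Lipschitz,
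\[
|\Delta|^2+(t_2-t_1)^2\le|\Delta+(t_2-t_1)v(u_2)|^2\le(t_2-t_1+16r)^2 .
\]
Thus $|\Delta|\le C\sqrt r=C\zeta^{4A}$ and $|u_2-u_1|\le C\zeta^{4A-5}$.

It follows that $E_n$ occupies a fraction at most $C\zeta^{A-5}$ of the interval of angles corresponding to $\Gamma$. Every compact subset of $E_n$ can be covered by finitely many such intervals with multiplicity at most two. Hence $\mathrm{Leb}(E_n)\le C\zeta^{A-5}$.
\end{proof}

\begin{lemma}\label{lem:first}
Let $\bl$ range over a compact subset of $(0,\infty)^N$, or let $N=2$ and $\bl=(1,\lambda)$ with $\lambda\in[0,1]$. Start the free flow from $\mu_\bl$. For a function $g$ of the state with $|g|\le1$, let $g_*$ be its value at the first contact in $[0,b]$, with $g_*=0$ if there is none. Then, uniformly in $\bl$ and $g$,
\[
\E g_*=b\int g\,d\nu+O(\eps b/L).
\]
\end{lemma}

\begin{proof}
The sum of $g$ over all contacts in $[0,b]$ has expectation $b\int g\,d\nu$. It differs from $g_*$ by at most the number of contacts in $[0,b]$ that are followed by another one within time $b$. So it is enough to show that the states having a further contact within time $b$ have $\nu_{12}$-measure $O(\eps/L)$.

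Under $\nu_{12}$, the particles $3,\dots,N$ are independent of each other and of the first two. By \eqref{eq:up1}, further contacts involving them contribute $O(\eps^2b)$.

For the pair $(1,2)$, suppose that $\lambda_1\ge\lambda_2$ and change the time unit so that $\lambda_1=1$. The time $b$ becomes at most $s=Cb$. The marginal of $\nu_{12}$ on the first particle is at most $C\eps\mu$. By Lemma \ref{lem:reg} with $N=1$, conditions (i) and (ii) of Lemma \ref{lem:fan} hold for this particle outside a set of measure $O(\eps b\zeta^{1/3})=O(\eps/L)$. Under (i) neither particle reflects before time $\zeta$, so they have no new contact before that time. Now fix $\omega$ and $(q_2,\varphi_2)$. Apply Lemma \ref{lem:fan} with $p\equiv q_1$ and with $z$ the path of the second particle. The remaining states have measure $O(\eps b\zeta)$.
\end{proof}

The bound \eqref{eq:up2} and Lemma \ref{lem:first} hold, with the same proofs and the same parameters, if the contact distance is $\eps\pm\eps^2$.

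\subsection{Macroscopic time}

Fix a smooth radial probability density $\chi$ supported in the unit disk, and let $\chi_w(x)=w^{-2}\chi(x/w)$. A \emph{random kick} adds independent vectors with density $\chi_w$ to all the $q_i$ and $v_i$.

\begin{lemma}\label{lem:resample}
Let $X$ be a state with $c_i>2w$ and $|v_i|\ge L^{-1/2}$ for all $i$. Apply a random kick, then the free flow for time $L$, and then an independent random kick. The law of the result is within $Cw$ in total variation of a mixture $\int\mu_{\bl'}\,\pi_X(d\bl')$. The probability measure $\pi_X$ is supported on the vectors with $|\lambda_i'-|v_i||\le2w$ for all $i$.
\end{lemma}

\begin{proof}
The particles evolve independently, so we may take $N=1$ and $X=(q_0,v_0)$. For a speed $s$ and a point $(q_1,v_1)$, define functions on $\Omega$ by
\[
F_s(q,\varphi)=\chi_w(q-q_0)\chi_w(se(\varphi)-v_0),\quad
\tilde F_s(q,\varphi)=\chi_w(q_1-q)\chi_w(v_1-se(\varphi)).
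\]
Their Lipschitz norms are $O(w^{-5})$, and $F_s=0$ unless $s\ge L^{-1/2}/2$. The density of the result at $(q_1,v_1)$ is
\[
2\pi|\cD|\int_0^\infty\left(\int F_s\cdot(\tilde F_s\circ\Phi^{sL})\,d\mu\right)s\,ds .
\]
Let $q_1\in\cD$ be more than $2w$ away from $\partial\cD$. By Theorem \ref{thm:mix}, we may replace the inner integral by $\int F_s\,d\mu\int\tilde F_s\,d\mu$, with a total error $O(w^{-10}e^{-c\sqrt L/2})=O(w)$.

The new expression is the density of a randomly kicked state $Z$. Here the position and direction of $Z$ have law $\mu$, and its speed is independent of them and distributed as the speed after the first kick. This density gives mass $O(w)$ to the excluded points $q_1$. Both densities have bounded support, so the two laws are $O(w)$-close in total variation.

Finally, after $Z$ is kicked its position and velocity are independent. The law of the position is $O(w)$-close to the uniform one on $\cD$, and the law of the velocity is invariant under rotations.
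\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Assume first that $T\le|\cD|\,|\log\eps|$, and let $m=\lfloor T/(\eps h)\rfloor$. By \eqref{eq:up1}, the probability of an encounter in $[0,T/\eps]$ outside the first $m$ big blocks is at most
\begin{equation}\label{eq:gaps}
C\eps(mL+h)\le C(1+T)/L .
\end{equation}

Fix the path $z$ of the second particle. Let $p_n^\pm$ be the probability that a unit speed particle, started from $\mu$ at time $nh$, comes within $\eps\pm\eps^2$ of $z$ during $[nh,nh+b]$. Let $U$ be the event that the first particle does not come within $\eps$ of $z$ in any of the first $m$ big blocks. We claim that
\begin{equation}\label{eq:sandwich}
\prod_{n<m}(1-p_n^+)-C\eps\le\mu(U)\le\prod_{n<m}(1-p_n^-)+C\eps .
\end{equation}

Give the first particle independent random kicks at the ends of all blocks. Under $\mu$, it finishes a big block within $2w$ of $\partial\cD$ with probability $O(w)$. By Lemma \ref{lem:resample} and induction, outside an event of probability $O(mw)$ its positions and directions at the times $nh$, $n<m$, can be coupled to agree with independent samples from $\mu$. Its speed stays within $2mw$ of $1$. Replacing the speed by $1$ moves the particle by less than $\eps^3$ during a big block.

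By Lemma \ref{lem:reg}, the unkicked trajectory is $\eta$-regular on all blocks in $[0,mh]$ outside a set of measure $O(\eps)$. Fix the initial direction and the kicks $k^1$, and apply Lemma \ref{lem:shadow} with $N=1$, $k^0=0$ and $\delta=Cw$. It maps the regular initial positions injectively, with Jacobian $1+O(\eps^3)$, to initial positions whose kicked trajectories stay within $\eps^3$ of the original ones. Integrate over the direction and the kicks. Applying this to $U$ gives the upper bound in \eqref{eq:sandwich}, and applying it to the complement of $U$ gives the lower bound.

We now average over the second particle. Write $\rho=\rho(\lambda)$. By \eqref{eq:up2}, $p_n^\pm\le\eps b\rho+C\eps^2b$ for every $z$. By Lemma \ref{lem:first} with $g=1$, $\E p_n^\pm\ge\eps b\rho-C\eps b/L$. Hence $\E|p_n^\pm-\eps b\rho|\le C\eps b/L$, and
\[
\E\Bigl|\prod_{n<m}(1-p_n^\pm)-(1-\eps b\rho)^m\Bigr|\le Cm\eps b/L\le CT/L .
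\]
Also $(1-\eps b\rho)^m=e^{-\rho T}+O((1+T)/L)$. Together with \eqref{eq:gaps} and \eqref{eq:sandwich}, this bounds the error in Theorem \ref{thm1} by $C|\log\eps|/L$, uniformly in $\lambda$.

At $T=|\cD|\,|\log\eps|$ we have $e^{-\rho T}\le\eps^2$, so the bound extends to larger $T$ by monotonicity. The theorem follows with any $a<1/(144A)$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:hard}

We use the same blocks and kicks. The new point is to exclude quick returns after a real collision. Since the incoming speeds are fixed, the outgoing state has a singular distribution. In this section, all $o(\cdot)$ estimates are uniform for $\bl$ in compact subsets of $(0,\infty)^N$.

\subsection{Microscopic and mesoscopic time}

\begin{lemma}\label{lem:after}
Let $t\in[0,b-1]$. Outside a set of $\nu_{12}$-measure $o(\eps)$, uniformly in $t$, the hard trajectory that begins with the collision \eqref{eq:coll} at time $t$ has the following properties. Its outgoing speeds exceed $2L^{-1/2}$, and it has no collision between disks in $(t,h]$. With $2\eta$ in place of $\eta$, it satisfies {\rm(R1)} and {\rm(R2)} on $[t,h]$, and {\rm(R3)} at the times $b$ and $h$.
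\end{lemma}

\begin{proof}
The hard and free flows agree until the next contact, so we study the free trajectory of the outgoing state. Primes denote outgoing quantities.

\smallskip
{\bf Step 1: The scatterers and the other particles.}
The weight in \eqref{eq:flux} and the rule \eqref{eq:coll} are invariant under a simultaneous rotation of $v_1,v_2,\omega$. Hence the joint distribution of the outgoing speeds and of $(q_i,\varphi_i')$, for any one $i$, is at most $C\eps$ times the product of a probability measure and $\mu$. By Lemma \ref{lem:reg} with $N=1$, after discarding measure $O(\eps h\zeta^{1/3})$ we may assume the following.
\begin{itemize}
\item Every particle is more than $3\zeta$ away from $\partial\cD$ at the times $t$, $b$ and $h$.
\item Every wall $c_i$ satisfies (R1) with $2\eta$ on $[t,h]$.
\item The paths of particles $1$ and $2$, run at unit speed, satisfy condition (ii) of Lemma \ref{lem:fan} with $s=Ch$.
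\end{itemize}
By \eqref{eq:up1}, after discarding measure $O(\eps^2h)$, all pairs other than $(1,2)$ stay more than $2\eps$ apart. We also discard the set where $\langle v_1-v_2,\omega\rangle\le2\eta$, which has measure $O(\eps\eta)$.

Until the faster of particles $1$ and $2$ has traveled a distance $\zeta$, both move on straight lines, farther than $\zeta$ from $\partial\cD$. During this time $\dot c_{12}>2\eta$, by convexity of the distance. It remains to bound the outgoing speeds from below, and to show that the two particles stay more than $r$ apart from then until time $h$.

\smallskip
{\bf Step 2: Outgoing coordinates.}
Suppose that $v_1$ and $v_2$ are not parallel. Then $(\varphi_1,\varphi_2,\omega)\mapsto(v_1',v_2')$ is a local diffeomorphism into the sphere
\[
|v_1'|^2+|v_2'|^2=\lambda_1^2+\lambda_2^2 .
\]
Indeed, the momentum $v_1'+v_2'=v_1+v_2$ and the direction of $v_1'-v_2'\ne0$ are local coordinates on this sphere. The momentum is a local diffeomorphic image of $(\varphi_1,\varphi_2)$. For fixed $\varphi_1,\varphi_2$, the direction of $v_1'-v_2'$ rotates twice as fast as $\omega$.

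It follows that on an open set of $(\varphi_1,\varphi_2,\omega)$ of full measure, the two outgoing speeds are positive and different, and $(|v_2'|,\varphi_1',\varphi_2')$ are local coordinates. Fix $\bl$ and $\gamma>0$. Take a compact subset of this open set whose complement has measure less than $\gamma$. Cover it by finitely many charts that are rectangular boxes in the outgoing coordinates. We choose them so that in each chart the outgoing speeds are bounded away from zero, the same particle is always the faster one, and the inverse coordinate map has bounded $C^2$ norm. By the inverse function theorem with parameters, this can be done uniformly for incoming speeds near $\bl$.

\smallskip
{\bf Step 3: The colliding pair.}
Consider a chart in which particle $1$ is faster; the other case is symmetric. Fix $q_2$, $|v_2'|$ and $\varphi_2'$. This fixes the path $z$ of particle $2$ and the speed of particle $1$. The latter starts in the direction $\varphi_1'$ from the point
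\[
p(\varphi_1')=q_2-\eps\,\omega(\varphi_1'),\qquad\text{where }|p'|,|p''|\le C_\gamma\eps\le r .
\]
In these variables $\nu_{12}$ has density at most $C_\gamma\eps$. Choose the time unit in which particle $1$ has speed one and apply Lemma \ref{lem:fan}. Among the states kept in Step 1, those for which the pair comes within $r$ again have measure at most $C_\gamma\eps h\zeta$.

Summing over the charts, the exceptional set has measure at most $C\gamma\eps+C_\gamma\eps h\zeta^{1/3}$, for all incoming speeds near $\bl$. Since $\gamma$ is arbitrary and $h\zeta^{1/3}\to0$, the lemma follows.
\end{proof}

Call a big block \emph{good} if it starts from a state without overlaps, the hard trajectory is $\eta$-regular on it and has at most one collision between disks, and the final speeds are at least $L^{-1/2}$. Call a small block \emph{good} if the hard trajectory is $\eta$-regular on it and has no collision between disks.

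\begin{proposition}\label{prop:block}
Start the hard flow from $\mu_\bl$ and apply a random kick at time $b$. Then both $[0,b]$ and $[b,h]$ are good with probability $1-o(\eps b)$. Let $W$ be the event that $[0,b]$ is good and contains a collision between disks, and let $\bl'$ be the speeds at its end. Then, uniformly in measurable $g$ with $|g|\le1$,
\begin{equation}\label{eq:onestep}
\E\bigl(g(\bl')1_W\bigr)=\eps b\left(\int g\,dK(\bl,\cdot)+o(1)\right).
\end{equation}
\end{proposition}

\begin{proof}
First omit the kick. We discard the following events for the free trajectory:
\begin{itemize}
\item an initial overlap, which has probability $O(\eps^2)$;
\item failure of $2\eta$-regularity on $[0,b]$ or $[b,h]$, which has probability $O(h\eps^3)$ by Lemma \ref{lem:reg};
\item a contact in $[b-1,h]$, which has probability $O(\eps L)$;
\item a contact in $[0,b-1]$ at which the state lies in the exceptional set of Lemma \ref{lem:after} for the pair concerned, which has probability $o(\eps b)$ by \eqref{eq:flux}.
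\end{itemize}
On the remaining event both blocks are good for the hard trajectory, even with $2\eta$ and $2L^{-1/2}$ in place of $\eta$ and $L^{-1/2}$. Moreover, $W$ occurs exactly when the free trajectory has a contact in $[0,b]$, and then $\bl'$ is given by \eqref{eq:coll} at the first contact. So \eqref{eq:onestep} follows from Lemma \ref{lem:first} and a comparison of \eqref{eq:flux} with \eqref{eq:K}.

Now fix the initial velocities and the kick. Lemma \ref{lem:shadow}, with parameter $2\eta$, maps the remaining initial positions injectively and with Jacobian $1+O(\eps^3)$ to positions for which both blocks of the kicked trajectory are good. Integrating over the velocities and the kick proves the first claim.
\end{proof}

\subsection{Macroscopic time}

Replacing $f$ by an $L^1$-close density changes the law of $\Lambda^\eps$ only slightly in total variation, uniformly for small $\eps$. We may therefore assume that $f$ is Lipschitz. We also omit the conditioning on the absence of overlaps, since an overlap has probability $O(\eps^2)$.

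Fix $T>0$ and let $m=\lceil T/(\eps h)\rceil$. The \emph{record} of a trajectory is the list of pairs (collision time multiplied by $\eps$, outgoing vector of speeds) over its collisions between disks in $[0,mh]$. It takes values in a disjoint union of Euclidean spaces. The record of the limiting Markov process is the list of its jump times in $[0,T]$ and its states after these jumps.

\begin{proposition}\label{prop:kicked}
Start the hard flow from $f\,d\mu_\bl$ and apply independent random kicks at the ends of all blocks. With probability tending to one, all blocks in $[0,mh]$ are good. The record converges in law to that of the Markov process of Theorem \ref{thm2}.
\end{proposition}

\begin{proof}
{\bf Step 1: A Markov chain.}
Let $X_0$ be the initial state. Given $X_n$, run the hard flow for time $b$. If this big block is not good, kill the chain. Otherwise apply a random kick, the \emph{free} flow for time $L$ and another random kick, and call the result $X_{n+1}$. As long as the small blocks are good, $X_n$ is the state of the kicked hard trajectory just after time $nh$.

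Lemma \ref{lem:resample} applies at the end of every good big block. Let $\bar X_n$ be the chain in which the passage through each small block is replaced by a sample from the mixture given by that lemma. The laws of $(X_n)_{n\le m}$ and $(\bar X_n)_{n\le m}$ differ by $O(mw)$ in total variation. For $n\ge1$, the conditional law of $\bar X_n$ given the past and its own speeds $\bar\bl_n$ is $\mu_{\bar\bl_n}$. In particular $(\bar\bl_n)_{n\ge1}$ is a Markov chain.

\smallskip
{\bf Step 2: Its limit.}
Since $f$ is bounded, the first big block is good and free of collisions between disks with probability $1-O(\eps b)$. Proposition \ref{prop:block} describes each later step. The chain is killed with probability $o(\eps b)$. It has a collision with the law \eqref{eq:onestep}, and otherwise keeps its speeds. In both cases the speeds are then displaced by $O(w)$, which is negligible even after $\eps^{-2}$ steps.

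The kernel $K(\bl,\cdot)$ is weakly continuous in $\bl$ and has positive total mass $\bar K(\bl)$. It is carried by $(0,\infty)^N$, by Step 2 of the proof of Lemma \ref{lem:after}. Also $b/h\to1$. Suppose the chain starts from speeds that converge to a point $\bl_*\in(0,\infty)^N$. Then the rescaled time of its first collision and the speeds after it converge jointly to an exponential variable of rate $\bar K(\bl_*)$ and an independent sample from $K(\bl_*,\cdot)/\bar K(\bl_*)$. The probability of being killed earlier tends to zero. By the Markov property, the convergence extends to any fixed number of collisions.

The limiting process conserves energy, so its rates are bounded. It has finitely many jumps in $[0,T]$ and almost surely none at $T$. Therefore the chain survives $m$ steps with probability tending to one, and its record converges in law. Moreover, for every $\gamma>0$ there is a compact set $\mathcal C\subset(0,\infty)^N$ that contains its speeds up to step $m$ with probability at least $1-\gamma$, for small $\eps$. The same statements hold for $X_n$.

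\smallskip
{\bf Step 3: The small blocks.}
Whether the small block following $X_n$ is good depends only on $X_n$ and the next kick. We compare $X_n$ with $\bar X_n$ and use Proposition \ref{prop:block}; for $n=0$ we use that $f$ is bounded. The probability that the speeds of $X_n$ lie in $\mathcal C$, its big block is good, and its small block is not, is at most $o(\eps b)+O(mw)$. The sum over $n<m$ tends to zero. Since $\gamma$ is arbitrary, all blocks are good with probability tending to one.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

It remains to remove the kicks. Fix the initial directions and the kicks $k^0$ in $(0,mh)$. Apply Lemma \ref{lem:shadow} with $k^1=0$, $y=0$ and $\delta=Cw$. It maps the initial positions whose kicked trajectories are $\eta$-regular injectively to initial positions whose true trajectories are nonsingular on $[0,mh]$. The Jacobian is $1+O(\eps^3)$. The initial position moves by $O(\eps^3)$, so the value of $f$ changes by $O(\eps^3)$. The two records have the same length, and their entries differ by $O(\eps^3)$.

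Let $\mathcal O$ be an open set of records, and let $\mathcal O_\gamma$ consist of its points at distance more than $\gamma$ from the complement. Changing variables and then integrating over the directions and kicks, we obtain for small $\eps$
\begin{multline*}
\Prob(\text{the true trajectory is nonsingular and its record is in }\mathcal O)\\
\ge\Prob(\text{the kicked trajectory is $\eta$-regular and its record is in }\mathcal O_\gamma)-C\eps^3 .
\end{multline*}
Let $\eps\to0$ and then $\gamma\to0$. By Proposition \ref{prop:kicked}, the lower limit of the left side is at least the probability of $\mathcal O$ for the Markov process. Taking $\mathcal O$ to be the whole space shows that the true trajectory is nonsingular with probability tending to one. By the portmanteau theorem, its record converges in law.

The speeds are constant between collisions of disks, and the jump times of the limit are almost surely distinct. So convergence of the records for every $T$ gives convergence in the Skorokhod space. \qed

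\end{document}
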